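\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Gauge Obstructions and Generic Universal Dynamics of Nonholonomic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\I{\mathbb{I}}
\def\Ball{\mathbb{B}}
\def\Ham{\mathcal{H}}
\def\Sp{\mathcal{S}}
\def\Om{\boldsymbol{\Omega}}
\def\gam{\boldsymbol{\gamma}}
\def\rh{\boldsymbol{\rho}}
\def\eps{\epsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\tr{\operatorname{tr}}

\begin{document}
\maketitle

\begin{abstract}
We consider nonholonomic systems with symmetry that have three degrees of freedom and a two-dimensional shape space, as the Chaplygin sphere does. A quadratic form on the shape space, the \emph{spin tensor}, obstructs the construction of a twisted Poisson bracket by gauge transformations. We prove that, for a generic potential, the motion near a stable equilibrium where this tensor is nonzero is either trivial or \emph{universal}. In the first case every nonstationary orbit runs from one steady rotation to another. In the second, the return maps approximate every orientation-preserving embedding of the three-dimensional ball (at least every volume-preserving one, if the tensor is traceless). The same method shows that a generic convex body rolling on a plane under gravity is universal arbitrarily close to rest. In particular, an open and dense set of convex bodies have strange attractors. This holds for homogeneous bodies, and for every prescribed inertia tensor except a spherical one, for which it is false.
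\end{abstract}

\tableofcontents

\section{Introduction}

A nonholonomic system conserves energy, but the bracket that governs it violates the Jacobi identity. The consequences vary widely. The Chaplygin sphere becomes Hamiltonian after reduction and a change of time \cite{BM01}. The rattleback obeys the same equations with another shape, and shows strange attractors in computer experiments \cite{BM03}.

In this paper we determine what happens generically near a stable equilibrium, in the dimension of these two examples, once the basic obstruction to Hamiltonization is present. Either the motion has no recurrence apart from two steady rotations, or it contains every robust form of three-dimensional dynamics. A generic rolling body is of the second kind.

\subsection{Hamiltonization and its obstruction}

Balseiro and Garc\'ia-Naranjo \cite{BGN} showed that a nonholonomic system is described by a whole family of almost Poisson brackets, related by gauge transformations in the sense of \cite{SW}. For rigid bodies with generalized rolling constraints they found a member of this family whose reduction is twisted Poisson, and even conformally Poisson. They also drew attention to how little is known about the distance between nonholonomic brackets and Poisson brackets. Later work tied the success of the method to conserved momenta \cite{GNM,BY}.

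The reduced phase space of their examples is a rank three vector bundle over a surface. On such a space there is a distinguished momentum $s$, the spin. The part of $\dot s$ that is quadratic in the shape velocity is a tensor $\Sp$, which depends neither on the gauge nor on the potential. It vanishes for all the bodies of \cite{BGN}, and it must vanish if the method is to succeed (Remark \ref{R:gauge}). Our subject is the dynamics when $\Sp\neq0$.

\subsection{Chaos in the motion of rolling bodies}

Borisov and Mamaev \cite{BM02} arranged rolling problems in a hierarchy according to their integrals, invariant measures and Poisson structures. At the bottom lies the general convex body. Its strange attractors were discovered numerically in \cite{BM03}, and discrete Lorenz attractors were later observed in \cite{GGK,GG}.

The rigorous literature deals with weaker properties. Kozlov \cite{Kozlov} found obstructions to an invariant measure. Dullin and Tsygvintsev \cite{DT} proved analytic non-integrability of the ellipsoidal rattleback for a large set of parameters. Arioli and Koch \cite{AK} gave a computer-assisted proof of the existence of reversing orbits.

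Small oscillations were analysed by averaging by Markeev \cite{Markeev} and Pascal \cite{Pascal}; see also \cite{MT}. The averaged system is integrable, and it is even Hamiltonian for a singular Poisson structure \cite{YTM}. It contains a heteroclinic cycle, along which the spin reverses twice. That cycle is our starting point.

\subsection{Universal dynamics}

The notion of universality is due to Bonatti and D\'iaz \cite{BD} and to Turaev \cite{Turaev}. It is generic near elliptic points of area-preserving maps \cite{GelT} and of reversible planar maps \cite{GonT}. These theorems allow arbitrary perturbations within the class of maps considered. Berger, Florio and Peralta-Salas \cite{BFP} obtained area-preserving universality within a much smaller class, that of Beltrami fields. Our class is small as well: the flow lives in five dimensions, and we may change only one function of two variables, the potential or the shape of the body.

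We borrow several ideas. Writing a target map as a long composition of elementary maps, realized by successive passages near saddles, is Turaev's strategy \cite{Turaev}. Using flat perturbations of a normal form goes back at least to Broer and Vegter \cite{BV}. The spiral geometry near a bifocus is described in \cite{FS}, and H\'enon-like attractors near a bifocal loop are studied in \cite{Rod}. Lemma \ref{L:dense} is a real version of the Anders\'en--Lempert argument \cite{AL}. The new steps are the realization of all linear maps and of variable Jacobians by spin reversals (Section \ref{SS:model}), and the control of the reversals by a function on the shape space (Sections \ref{SS:windows} and \ref{SS:kicks}).

\subsection{Outline and main results of the paper}

Section \ref{S:Example} introduces the rolling body. Section \ref{S:Geometry} defines the spin tensor and universality, and proves an approximation theorem for a model of the cycle (Theorem \ref{T:model}).

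Section \ref{S:Nonho} transfers this theorem to mechanics (Theorem \ref{T:perturb}) and proves our first main result, Theorem \ref{T:main}. Fix the kinetic energy and the constraints, and take a generic potential. Let $f_1,f_2$ be the directions of the normal modes at a local minimum where $\Sp\ne0$, and put $\Sp_j=\Sp(f_j,f_j)$. Then the motion at low energy is as follows.
\begin{center}
\begin{tabular}{|c|c|}\hline
$\Sp_1\Sp_2>0$ & one source, one sink, and orbits joining them\\ \hline
$\Sp_1\Sp_2<0$, \ $\tr\Sp\neq0$ & universal\\ \hline
$\Sp_1\Sp_2<0$, \ $\tr\Sp=0$ & universal for volume-preserving maps\\ \hline
\end{tabular}
\end{center}

In Section \ref{S:Back} we keep gravity as the only force and vary the shape. Our second main result, Theorem \ref{T:body}, says that a generic convex body is universal. Corollary \ref{C:attractors} deduces that strange attractors occur for an open and dense set of bodies.

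Throughout, \emph{generic} means belonging to a residual set in the $C^\infty$ topology. We make no claim about any particular body, such as those simulated in \cite{BM03,GGK}.

\section{Motivating Example: A Convex Body Rolling on a Plane}\label{S:Example}

\subsection{The equations of motion}

Consider a body of unit mass and inertia tensor $\I$ that rolls without slipping on a horizontal plane, under gravity $g>0$. Let $\gam\in S^2$ be the upward vertical and $\Om$ the angular velocity, both in the body frame. The shape is encoded by the height $h(\gam)>0$ of the center of mass. We assume that $h$ is smooth and that $\nabla^2h+h\operatorname{Id}>0$, so that the body is strictly convex.

The vector from the contact point to the center of mass is $\rh=h\gam+\nabla h$. Put $J\xi=\I\xi+\rh\times(\xi\times\rh)$. The reduced equations are \cite{BM02}
\begin{equation}\label{E:body}
J\dot\Om=J\Om\times\Om-\rh\times(\Om\times\dot\rh)+g\,\gam\times\rh,\qquad \dot\gam=\gam\times\Om .
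\end{equation}
They conserve $\Ham=\frac12J\Om\cdot\Om+gh$, and they imply
\begin{equation}\label{E:area}
\frac{d}{dt}(J\Om\cdot\gam)=\gam\cdot\big(\dot\rh\times(\Om\times\rh)\big).
\end{equation}
For the Chaplygin sphere $h$ is constant and the right side of \eqref{E:area} vanishes.

\subsection{Oscillations and spin}

Take a local $J$-orthonormal frame $\xi_1,\xi_2,\xi_3$ with $\xi_3$ a positive multiple of $\gam$. Write
\[
\Om=p_1\xi_1+p_2\xi_2+s\,\xi_3,\qquad f_j=\gam\times\xi_j ,
\]
so that $\dot\gam=p_1f_1+p_2f_2$. Let $\gam_0$ be a nondegenerate minimum of $h$, with value $h_0$ and Hessian $M$. Choose the frame so that $g\,Mf_j\cdot f_k=\omega_j^2\delta_{jk}$ at $\gam_0$. Denote by $b_{kj}$ the coefficient of $sp_j$ in $\dot p_k$ at $\gam_0$.

\begin{proposition}\label{P:body}
\begin{enumerate}
\item[(i)] We have $b_{11}/\omega_1^2+b_{22}/\omega_2^2=0$. Moreover $b_{11}\ne0$ if and only if $f_1\cdot f_2\neq0$.
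\item[(ii)] If $M$ is replaced by $tM$, with $\I$, $\gam_0$ and $h_0$ fixed, then $b_{12}$ and $b_{21}$ are nonconstant affine functions of $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
At $\gam_0$ we have $\rh=h_0\gam_0$ and $\dot\rh=(h_0+M)\dot\gam$. Put $c=h_0|\xi_3|$.

The right side of \eqref{E:area} equals $-h_0\,\Om\cdot M\dot\gam$ there, and $s=|\xi_3|\,J\Om\cdot\gam$. So the coefficient of $p_j^2$ in $\dot s$ is $-c\,\xi_j\cdot Mf_j$. Conservation of energy gives $b_{jj}=c\,\xi_j\cdot Mf_j$.

The vectors $f_j^*=gMf_j/\omega_j^2$ form the basis of $\gam_0^\perp$ dual to $f_1,f_2$, and $\xi_j\cdot f_j^*=f_j\cdot(\gam_0\times f_j^*)$. The sum of these two numbers is the trace of a rotation by a right angle, which is zero. The first vanishes exactly when $f_1^*$ is parallel to $f_1$, that is, when $f_1\perp f_2$. This proves (i).

Next, $\dot p_k=\xi_k\cdot J\dot\Om-\xi_k\cdot J(p_1\dot\xi_1+p_2\dot\xi_2+s\dot\xi_3)$. The Hessian enters the coefficient of $sp_j$ only through $\dot\rh$ in \eqref{E:body}, and it contributes $c\,\xi_k\cdot Mf_j$. For $k\ne j$, both $Mf_j$ and the projection of $\xi_k$ to $\gam_0^\perp$ are nonzero and orthogonal to $f_k$. Their scalar product is therefore nonzero, which proves (ii).
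\end{proof}

\section{Geometric Setting}\label{S:Geometry}

\subsection{The spin tensor}

Consider a nonholonomic system with a free and proper symmetry. We assume that the constraint distribution has rank three and projects onto the tangent bundle of the shape space $\bar Q$, and that $\bar Q$ is a closed surface.

Take a local invariant orthonormal frame $\xi_1,\xi_2,\xi_3$ of the distribution, with $\xi_3$ tangent to the group orbits. The projections $f_1,f_2$ of $\xi_1,\xi_2$ are orthonormal for a metric on $\bar Q$. Let $p_1,p_2,s$ be the corresponding momenta, and let $U\in C^\infty(\bar Q)$ be the potential. The energy is $\Ham=\frac12(p_1^2+p_2^2+s^2)+U$, and the reduced vector field $X$ has the form
\begin{equation}\label{E:red}
\begin{aligned}
\dot q&=p_1f_1+p_2f_2,\\
\dot p_k&=-f_k(U)+s\sum_jb_{kj}p_j+(\text{terms in }p_ip_j\text{ and }s^2),\\
\dot s&=\Sp(\dot q,\dot q)+s\,\varpi(\dot q).
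\end{aligned}
\end{equation}
Conservation of energy gives $\Sp(\dot q,\dot q)=-\sum b_{kj}p_kp_j$. We call $\Sp$ the \emph{spin tensor}. It is defined up to the sign of $\xi_3$, which will not matter. The field $X$ is reversed by $R(q,p,s)=(q,-p,-s)$. Equations \eqref{E:body} are of this form, with $U=gh$.

\begin{remark}\label{R:gauge}
An invariant semi-basic dynamical gauge transformation \cite{BGN} changes only the brackets of the momenta with one another. In any such gauge, the characteristic distribution of the reduced bracket is the kernel of $ds-\sum_j\{s,p_j\}f^j$, where $f^j$ is the coframe dual to $f_j$. If this distribution is integrable, the functions $\{s,p_j\}$ do not depend on $p_1,p_2$. Since $\dot s=\sum\{s,p_j\}p_j$, this forces $\Sp=0$.

Conversely, suppose that $\Sp=0$. A gauge by a multiple of ${\bf i}_X(\xi^1\wedge\xi^2\wedge\xi^3)$, as in \cite{BGN}, turns the form into $ds-s\varpi$. If also $d\varpi=0$, the distribution is integrable and the bracket is twisted Poisson by \cite{BGN}. Compare \cite{GNM,BY}.
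\end{remark}

\subsection{Return maps}

Let $\Ball$ be the closed unit ball of $\R^3$.

\begin{definition}
An embedding $G:\Ball\to\R^3$ is a \emph{return map} of $X$ if the following holds. There is a closed ball $\Ball'$ whose interior contains $\Ball\cup G(\Ball)$, and an embedding $\Psi$ of $\Ball'$ into an energy level, transverse to $X$. For each $x\in\Ball$, the forward orbit of $\Psi(x)$ first returns to $\Psi(\Ball')$ at $\Psi(G(x))$.

The system is \emph{universal} at an equilibrium if, for every neighborhood of it, the return maps whose orbit segments lie in that neighborhood are $C^\infty$-dense among the orientation-preserving embeddings $\Ball\to\R^3$. It is \emph{universal for volume-preserving maps} if their closure contains those embeddings of Jacobian one.
\end{definition}

By transversality and compactness, a return map persists and varies continuously under small changes of $X$, of $\Ham$ and of the energy value.

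\subsection{A model of repeated spin reversals}\label{SS:model}

In this subsection everything depends on a parameter $\eps\to0$, not necessarily continuously. We are given $\ell=\ell(\eps)>0$ with $\ell=O(\eps^k)$ for every $k$. A family of functions is called
\begin{itemize}
\item \emph{moderate} if each derivative is $O(\eps^{-C})$ for some $C$;
\item \emph{tame} if each derivative is $O(\ell^{-C})$ for some $C$;
\item \emph{negligible} if each derivative is $O(\eps^k)$ for every $k$.
\end{itemize}
The function itself counts as a derivative, and $C$ may depend on the order.

We are also given $\mu,\nu\in\CC$ such that $\re\nu\to a_1>0$ and $\re\mu\to a_2>0$, while $\eps\im\mu$ and $\eps\im\nu$ have finite nonzero limits.

Let $\vartheta$ be an angle and $w\in\CC$. An \emph{odd passage} is a map $(\vartheta,w)\mapsto(\vartheta',w')$, defined for $w\ne0$ by
\begin{equation}\label{E:passage}
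w=u\,e^{i\vartheta'+\mu\tau},\qquad w'=u'e^{i\vartheta+\nu\tau},\qquad \tau\in\R .
\end{equation}
Here $u,u'$ are constants of modulus one, and $\tau$ is determined by $|w|$. An \emph{even passage} is given by the same formulas with $(\mu,\nu)$ replaced by $(\bar\nu,\bar\mu)$. A \emph{kick} is a map
\[
K(\vartheta,w)=(\vartheta,w+P(\vartheta)),\qquad |\vartheta|\le\sqrt\ell,
\]
with $P$ tame. A \emph{word} is a composition $\mathcal W=K_mT_m\cdots K_1T_1K_0$, where $m$ is even, the $K_j$ are kicks, and $T_j$ is a passage with the parity of $j$. We view words in the chart
\[
\psi(x,\zeta)=(\ell x,\ell\zeta),\qquad (x,\zeta)\in\R\times\CC=\R^3 .
\]

\begin{definition}
A smooth map $F:\R^3\to\R^3$ is \emph{attainable} if for every compact set and every $r$ there is an even $m$ with the following property. Whatever the constants $u_j,u_j'$ of the $m$ passages, there are kicks such that $\psi^{-1}\mathcal W\psi\to F$ in $C^r$ on the compact set. Along the corresponding orbits we require $\vartheta=o(\sqrt\ell)$ at each kick, and $|w|^{\pm1}=O(\ell^{-C})$ at each passage.
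\end{definition}

Compositions of attainable maps are attainable, because adjacent kicks merge. The \emph{shears} $(x,\zeta)\mapsto(x,\zeta+P(x))$ with polynomial $P$ are attainable with $m=0$.

\begin{lemma}\label{L:linear}
Every element of $SL_3(\R)$ is attainable. If $a_1\ne a_2$, so is every element of $GL_3^+(\R)$. The target may depend on $\eps$, provided that it stays in a compact subset of the group.
\end{lemma}

\begin{proof}
Consider a passage with exponents $(\mu,\nu)$ and a bounded constant $\tau$. Put $w^+=ue^{\mu\tau}$ and $w^-=u'e^{\nu\tau}$. Precede it by the constant kick $w^+$ and follow it by the constant kick $-w^-$. In the chart $\psi$, and up to a negligible error, the result is the linear map $(x,\zeta)\mapsto(x',\zeta')$ given by
\[
\zeta=w^+(ix'+\mu t),\qquad \zeta'=w^-(ix+\nu t),\qquad t\in\R .
\]
Its determinant is $-(\re\nu/\re\mu)\,e^{2\tau\re(\nu-\mu)}$. Introduce real coordinates by $\zeta=\mu w^+(z+iy)$ and $\zeta'=\nu w^-(y'-iz')$. Then
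\[
x'=\frac{y}{\re(1/\mu)},\qquad y'=z+x'\im(1/\mu)-x\im(1/\nu),\qquad z'=-x\re(1/\nu).
\]
Linear kicks before and after the passage remove the last two terms of $y'$. What remains is a cyclic permutation of the coordinates, with weights that are moderate together with their inverses.

Now take $m$ passages. Since the imaginary parts of the exponents are of order $1/\eps$, a choice of $\tau=O(\eps)$ gives $w^+$ any argument we wish. We choose $\tau_1=0$ and then $\tau_2,\dots,\tau_{m-1}=O(\eps)$ successively, so that the number $\mu w^+$ of each passage is a real multiple of the number $i\nu w^-$ of the previous one. The coordinates $(y,z)$ of that passage are then proportional to the coordinates $(y',z')$ of the previous one.

A further linear kick adds arbitrary moderate multiples of $x$ to $y$ and $z$. Because the coordinates are permuted cyclically, any three consecutive kicks suffice to insert any moderate elementary matrix, written in the initial coordinates. If $m=3n_0+1$, we obtain all the products $DE$, where $D$ is the map without further kicks and $E$ is a product of $n_0$ moderate elementary matrices.

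Gaussian elimination with pivoting writes each matrix in $SL_3(\R)$ as a product of a bounded number of elementary matrices, with entries bounded by a polynomial in its norm. So for a fixed large odd $n_0$, the factor $E$ can be any moderate matrix of determinant one. Both $D$ and $D^{-1}$ are moderate, and
\[
\det D=e^{2\tau_m\re(\mu-\nu)}(1+O(\eps)).
\]
Given the target $G$, choose a bounded $\tau_m$ with $\det D/\det G\to1$. If $\det G=1$, take $\tau_m=0$. Then choose $E$ so that $DE=cG$ with $c\to1$.
\end{proof}

All these maps have constant Jacobian. To obtain a variable one, we stretch a thin tube along a spiral during one passage and undo the resulting distortion during the next.

\begin{lemma}\label{L:dilation}
If $a_1\ne a_2$, then $(x,\zeta)\mapsto(x,e^{\phi(x)}\zeta)$ is attainable for every smooth real function $\phi$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ has compact support. We first build a word with two passages. Put $\sigma=\ell^{-1/4}$, and parametrize the three successive angles by
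\[
\vartheta_0=\ell x,\qquad\vartheta_1=\sigma\ell x,\qquad\vartheta_2=-\ell x .
\]
Let $L$ be a large integer, define $\tau_0$ by $e^{\tau_0\re\mu}=\ell^{-L}$, and put
\[
\tau(x)=\tau_0+\phi(x),\qquad \tilde\tau(x)=\tau_0+\tau_1-\phi(x)-\frac{2\ell x}{\im\nu},
\]
with a constant $\tau_1$ to be chosen. Consider the curves
\[
w_0^+=u_1e^{i\vartheta_1+\mu\tau},\quad w_1^-=u_1'e^{i\vartheta_0+\nu\tau},\quad
w_1^+=u_2e^{i\vartheta_2+\bar\nu\tilde\tau},\quad w_2^-=u_2'e^{i\vartheta_1+\bar\mu\tilde\tau}.
\]
As kicks take $w_0^+$, $w_1^+-w_1^-$ and $-w_2^-$, regarded as functions of $\vartheta_0$, $\vartheta_1$ and $\vartheta_2$ respectively. The word sends $(\ell x,0)$ to $(-\ell x,0)$. The argument of $w_1^-/w_1^+$ does not depend on $x$. We can therefore choose $\tau_1=O(\eps)$ so that
\begin{equation}\label{E:align}
\nu w_1^-=\varrho\,\bar\nu w_1^+,\qquad \varrho=e^{(\tau-\tilde\tau)\re\nu}.
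\end{equation}

We linearize the word along $w=0$. For a nearby orbit, let $x_j$ be the parameter of its angle $\vartheta_j$, and let $\zeta_j$ be its displacement in $w$ from the corresponding curve at $x_j$. The kicks do not change $\zeta_j$. Write $x_1=x_0+\alpha/\ell=x_2+\tilde\alpha/\ell$, and let $\tau(x_0)+\beta$ and $\tilde\tau(x_2)+\tilde\beta$ be the parameters of its two passages. To first order,
\begin{align*}
\zeta_0&=w_0^+(i\sigma\alpha+\mu\beta), &
\zeta_1&=w_1^-\big(-i\alpha+\nu(\beta-\tau'\alpha/\ell)\big),\\
\zeta_2&=w_2^-(i\sigma\tilde\alpha+\bar\mu\tilde\beta), &
\zeta_1&=w_1^+\big(i\tilde\alpha+\bar\nu(\tilde\beta-\tilde\tau'\tilde\alpha/\ell)\big).
\end{align*}
Equate the two expressions for $\zeta_1$, divide by $\bar\nu w_1^+$ and use \eqref{E:align}. The imaginary and real parts give
\[
\tilde\alpha=-\varrho\alpha,\qquad \tilde\beta=\varrho(\beta+c\alpha),\qquad
c=2\im\frac1\nu-\frac{\tau'+\tilde\tau'}{\ell}=2\im\frac1\nu+\frac2{\im\nu}.
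\]
The terms of order $1/\ell$ have cancelled. Hence
\[
\zeta_2=\varrho\,w_2^-\Big(\overline{\zeta_0/w_0^+}+c\bar\mu\alpha\Big).
\]
The quantity $\sigma\alpha$ is a moderate linear function of $\zeta_0/w_0^+$, so the last term is negligible. Thus, up to a negligible error, the linearization is
\begin{equation}\label{E:flip}
(x,\zeta)\longmapsto\big(-x,\;C\,e^{2(\re\nu-\bar\mu)\phi(x)}\,\bar\zeta\,\big),
\end{equation}
where $C$ is a constant with $|C|\to1$.

To control the nonlinear terms, divide $w$ by $e^{\tau_0\re\mu}$ at the two ends of the word and by $e^{\tau_0\re\nu}$ in the middle. This produces a word of the same kind with $\tau_0=0$, whose tame bounds do not depend on $L$. The chart becomes $w=\ell^{L+1}\zeta$. By Taylor's formula, for $L$ large in terms of $r$, the map $\psi^{-1}\mathcal W\psi$ differs from its linearization by $O(\ell)$ in $C^r$ on compact sets.

Follow this word by a second one, built from $\phi(-x)$. The maps \eqref{E:flip} are moderate, and their rapidly rotating factors cancel in the composition. Up to an error tending to zero in $C^r$, we get
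\[
(x,\zeta)\longmapsto\big(x,\;C'e^{4\re(\nu-\mu)\phi(x)}\zeta\big),\qquad |C'|\to1 .
\]
Lemma \ref{L:linear} removes $C'$. Since $\re(\nu-\mu)\to a_1-a_2\ne0$, a rescaling of $\phi$ finishes the proof.
\end{proof}

\begin{lemma}\label{L:dense}
Every orientation-preserving embedding $F:\Ball\to\R^3$ is a $C^r$-limit of compositions of elements of $SL_3(\R)$, polynomial shears and maps $(x,e^{\phi(x)}\zeta)$. If $F$ has Jacobian one, maps of the last kind are not needed.
\end{lemma}

\begin{proof}
Translations are compositions of conjugates of shears, so assume that $F(0)=0$. The family $t^{-1}F(t\,\cdot)$, followed by a path of matrices, joins $F$ to the inclusion. So $F$ is the time-one map of a time-dependent vector field on a moving ball. In the volume-preserving case this field can be taken divergence free, and it is then a curl. Approximate the field, or its vector potential, by polynomials. By the convergence of Euler's method and of the Lie--Trotter formula in $C^r$, it suffices to write each polynomial field as a sum of fields whose flows are of the permitted kinds.

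Powers of linear forms $\lambda$ span the polynomials. If $\Pi$ is a linear projection onto $\ker\lambda$, the field $y\mapsto\lambda(y)^k\Pi y$ has divergence $2\lambda^k$. Its flow is conjugate under $SL_3(\R)$ to $(x,e^{\phi(x)}\zeta)$ for suitable $\phi$. After subtracting such fields we may assume that the divergence vanishes. The field is then a sum of terms $\operatorname{curl}(\lambda^kv)=k\lambda^{k-1}\nabla\lambda\times v$ with $v$ constant. The flow of each term is conjugate to a shear.
\end{proof}

Together, the three lemmas prove the following.

\begin{theorem}\label{T:model}
Every embedding $\Ball\to\R^3$ of Jacobian one is a $C^r$-limit of attainable maps. If $a_1\neq a_2$, the same holds for every orientation-preserving embedding.
\end{theorem}

\section{Applications to Nonholonomic Systems}\label{S:Nonho}

\subsection{Rest states and deformations}

Let $q_0$ be a nondegenerate local minimum of $U$. The point $(q_0,0,0)$ is a stable equilibrium of \eqref{E:red}, which we call a \emph{rest state}. Choose $f_1,f_2$ to diagonalize the Hessian of $U$ at $q_0$, with eigenvalues $\omega_1^2,\omega_2^2$. Take coordinates $q_1,q_2$ centered at $q_0$ with $f_j(q_0)=\partial/\partial q_j$. From now on $b_{kj}$ denotes the value at $q_0$.

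\begin{definition}
The rest state is \emph{reversing} if $\omega_1/\omega_2\notin\mathbb Q$, $b_{11}b_{22}<0$ and $b_{12}b_{21}\ne0$.
\end{definition}

The next notion lets us treat changes of potential and changes of shape together.

\begin{definition}
A \emph{deformation rule} assigns to each $C^2$-small function $\eta$ supported near $q_0$ a vector field $X_\eta$ with a first integral $\Ham_\eta$, equal to $\Ham$ off the support of $\eta$. We require that
\[
X_\eta=X+V(q,p,s;\,{\bf j},\dot{\bf j}),\qquad {\bf j}=(\eta,\partial_1\eta,\partial_2\eta),
\]
where the dot is the derivative along $X$, and $V$ is smooth and vanishes for ${\bf j}=\dot{\bf j}=0$. At the rest state, the linear part of $V$ in $({\bf j},\dot{\bf j})$ must be $-c_*\sum_k\partial_k\eta\,\partial/\partial p_k$ for some $c_*\ne0$.
\end{definition}

Replacing $U$ by $U+\eta$ is a deformation rule with $c_*=1$.

\begin{theorem}\label{T:perturb}
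Fix a reversing rest state and a deformation rule. Let $F:\Ball\to\R^3$ be an orientation-preserving embedding, of Jacobian one if $b_{11}+b_{22}=0$. Let $r\in\mathbb N$ and $\delta>0$. Then there are functions $\eta_\eps$, tending to zero in $C^\infty$, with the following property. For every small $\eps$, the field $X_{\eta_\eps}$ has a return map at energy $U(q_0)+\eps^2/2$ that is $\delta$-close to $F$ in $C^r$. The support of $\eta_\eps$ and the orbit segments lie within $O(\eps)$ of $q_0$ and of the rest state, respectively.
\end{theorem}

The proof occupies Sections \ref{SS:normal}--\ref{SS:kicks}.

\subsection{The heteroclinic cycle}\label{SS:normal}

\begin{lemma}\label{L:normal}
Suppose that $\omega_1/\omega_2\notin\mathbb Q$. There are smooth coordinates $(z_1,z_2,s)\in\CC^2\times\R$, tangent at the rest state to $(\omega_1q_1-ip_1,\,\omega_2q_2-ip_2,\,s)$, in which $R(z,s)=(\bar z,-s)$ and $\Ham=U(q_0)+\frac12(|z|^2+s^2)$. After division of these coordinates by $\eps$, we have $X=N+Y$ on bounded sets, where $Y$ is negligible and $N$ is given by
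\begin{equation}\label{E:N}
\dot z_j=(\eps sA_j+i\Lambda_j)z_j,\qquad \dot s=-\eps\big(A_1|z_1|^2+A_2|z_2|^2\big).
\end{equation}
Here $A_j,\Lambda_j$ are smooth real functions of $\eps^2|z_1|^2,\eps^2|z_2|^2,\eps^2s^2$, with $A_j(0)=b_{jj}/2$ and $\Lambda_j(0)=\omega_j$.
\end{lemma}

\begin{proof}
The equivariant Morse lemma makes $\Ham$ quadratic, so that $X$ is tangent to spheres. Its linear part is $\dot z_j=i\omega_jz_j$, $\dot s=0$. The bracket with this field acts semisimply on the homogeneous polynomial fields tangent to spheres, and it exchanges the $R$-invariant ones with the reversible ones. Its kernel consists of the fields invariant under separate rotations of $z_1$ and $z_2$.

The usual normalization therefore makes the Taylor series of $X$ invariant under these rotations. The formal change of variables is generated by an $R$-invariant formal field tangent to spheres. Borel's construction with radial cutoffs realizes it by a smooth field with the same two properties.

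Reversibility and tangency to spheres give the resulting series the form \eqref{E:N}, and we realize $A_j,\Lambda_j$ by Borel's lemma. The remainder is flat at the origin, hence negligible after scaling. Finally, the resonant part of the term $-i\,b_{jj}sp_j$ in $\dot z_j$ is $\frac12b_{jj}sz_j$.
\end{proof}

We work on the unit sphere of the scaled coordinates, which is the energy level $U(q_0)+\eps^2/2$. Label the modes so that $a_1=b_{11}/2$ and $a_2=-b_{22}/2$ are positive. The poles $s=\pm1$ are equilibria of $N$. They are joined by the invariant two-spheres $W_1=\{z_2=0\}$, on which $s$ decreases, and $W_2=\{z_1=0\}$, on which $s$ increases.

Choose an integer $n=n(\eps)\to\infty$ so slowly that $n\le|\log\eps|$ and $\|Y\|_{C^n}\le\eps^{n^3}$ on the ball of radius two. Put
\[
\ell=\eps^n,\qquad\kappa=\eps^{n^2}.
\]
Call a family \emph{small} if each derivative is $O(\kappa^c)$ for some $c>0$. Smallness is preserved under multiplication by tame functions and under composition with tame maps. The field $Y$ is smaller than every power of $\kappa$.

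Near $W_1\cap\{|s|\le0.9\}$ we use flow-box coordinates for $N$. Let $t$ be the time elapsed since the crossing of $\{s=0\}$. Let $\theta$ and $\kappa_1w$ be the values of $\arg z_1$ and $z_2$ at that crossing, where $\kappa_1=\kappa$. We call $\theta$ the \emph{phase}. Near $W_2$ we exchange the two modes and use a scale $\kappa_2$ in place of $\kappa_1$.

Before the scaling by $\kappa_j$, these charts and their inverses are moderate. Indeed, the times involved are $O(1/\eps)$, and $N$ is $O(\eps)$ in the frame that rotates with its linear part.

\begin{lemma}\label{L:passage}
There are $\mu,\nu$ as in Section \ref{SS:model} and $\kappa_2=\kappa^{a_1/a_2+o(1)}$ with the following property. Where $|w|^{\pm1}=O(\ell^{-C})$, the transition of $X$ from a section $t=\mathrm{const}$ near $W_1$ to one near $W_2$ differs from an odd passage by a small map. The transition from $W_2$ to $W_1$ differs from an even passage by a small map. The orbits remain at a small distance from $W_1\cup W_2$.
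\end{lemma}

\begin{proof}
We first treat $N$, for which the choice of the constants $t$ is irrelevant. Near the pole $s=-1$, put $I_j=|z_j|^2$. Then
\[
\frac d{dt}\log z_j=F_j+\eps\,G_j(I_1,I_2),\qquad G_j(0,0)=0,
\]
with $G_j$ smooth uniformly in $\eps$. Set $\nu=-F_1/\eps$ and $\mu=F_2/\eps$. These numbers have the required limits.

Replace $z_j$ by $z_j\exp(H_{j1}(I_1)+H_{j2}(I_2))$, where $H_{jk}(0)=0$ and $H_{jk}'\,\dot I_k=-\eps G_j$ on the $I_k$-axis. On that axis $\dot I_k/(\eps I_k)$ is smooth and bounded away from zero, so $H_{jk}$ is smooth uniformly in $\eps$. In the new coordinates,
\[
\frac d{dt}\log z_j=F_j+\eps\,I_1I_2\,\tilde G_j(I_1,I_2).
\]

Fix a sufficiently small constant $d>0$, and follow an orbit from $|z_1|=d$ to $|z_2|=d$. The modulus $|z_1|$ decays and $|z_2|$ grows, both at rates of order $\eps$, and $|z_2|$ is small initially. So $I_1I_2$ is small throughout, and the time taken is $O(\eps^{-1}|\log\kappa|)$. In the variables $\log z_j$ the field is constant up to a small error. Hence, up to small errors in these variables, a transition that takes time $T$ satisfies
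\[
z_2^{\rm in}=d\,e^{i\arg z_2^{\rm out}}e^{-F_2T},\qquad z_1^{\rm out}=d\,e^{i\arg z_1^{\rm in}}e^{F_1T}.
\]
By rotational symmetry, the transition from $\{s=0\}$ to $\{|z_1|=d\}$ is a translation in $(\arg z_1,\log z_2)$, up to an error that is $|z_2|^2$ times a moderate function. The same holds on the way out, with the modes exchanged.

Write $T=T_0-\tau/\eps$. Choose $T_0$ so that $\tau=0$ corresponds to $|z_2|=\kappa_1$ on the initial section, and let $\kappa_2$ be the resulting value of $|z_1|$ on the final one. This gives \eqref{E:passage}. The transition from $W_2$ to $W_1$ is the inverse of this one, conjugated by $R:(\theta,w)\mapsto(-\theta,\bar w)$. It is therefore an even passage up to a small error.

It remains to compare $X$ with $N$. In the rotating frame, Gronwall's inequality shows that over a time $O(\eps^{-1}|\log\kappa|)$ their flows differ in $C^k$ by at most $\kappa^{-C_k}\eps^{n^3}$. This is smaller than every power of $\kappa$.
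\end{proof}

\subsection{Windows in the shape space}\label{SS:windows}

A function on $\bar Q$ acts on every orbit that passes over its support. We need supports that each act on a single reversal. We state the next two lemmas for $W_1$; they hold for $W_2$ with the modes exchanged.

\begin{lemma}\label{L:windows}
Given $m$, for small $\eps$ there are points $(t_i,\theta_i)\in W_1$, $i=1,\dots,m$, whose phases are at least $\sqrt\eps$ apart, such that the rectangles
\[
Q_i=\{|t-t_i|\le3\eps^2,\ |\theta-\theta_i|\le\sqrt\ell\}\subset W_1
\]
have the following properties.
\begin{enumerate}
\item[(i)] The projection to $\bar Q$ embeds $Q_i$. It is moderate with moderate inverse, and $\partial_tq_2/\partial_tq_1=O(\eps)$ together with its derivatives. We call the image a \emph{window}.
\item[(ii)] Suppose that a point at a small distance from $W_1\cup W_2$ projects into the $j$-th window. Then either it is at a small distance from $Q_j$, or it lies near $W_1\cap\{|s|<0.9\}$ and its phase is at least $\sqrt\eps/2$ away from every $\theta_i$.
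\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_1=v_1+iv_2$. In unscaled coordinates, the restriction of $q_2$ to $\{z_2=0\}$ is a quadratic form $Z(v_1,v_2,s)$ plus higher order terms. Since $q_2\circ R=q_2$,
\[
Z=c_0v_1^2+c_1v_2^2+c_2s^2+c_3v_2s .
\]
The manifold $\{z_2=0\}$ is invariant up to flat terms. By \eqref{E:red}, the coefficient of $sp_1$ in $\ddot q_2+\omega_2^2q_2$ is $b_{21}$. To first order $p_1=-v_2$, $\ddot v_2=-\omega_1^2v_2$ and $\dot s=0$. Comparing the coefficients of $v_2s$ gives $(\omega_2^2-\omega_1^2)c_3=-b_{21}$, so $c_3\ne0$.

On $W_1$, the map $\Pi=(\omega_1q_1/\eps,\,q_2/\eps^2)$ converges in $C^\infty$ to $(v_1,Z)$. Integration of \eqref{E:N} shows that
\begin{equation}\label{E:phase}
\theta=\arg z_1+\eps^{-1}\Theta_\eps(s),\qquad \Theta_\eps\to(\omega_1/a_1)\operatorname{artanh}s
\end{equation}
in $C^\infty$ on $|s|\le0.9$.

On the circle $v_1=\frac12$ put $(v_2,s)=\frac{\sqrt3}2(\cos\varphi,\sin\varphi)$. There
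\[
Z=\mathrm{const}+c\cos2(\varphi-\varphi_0),\qquad c\sin2\varphi_0\ne0 .
\]
A regular value is taken at exactly four points, namely $\varphi$, $\varphi+\pi$, $2\varphi_0-\varphi$ and $2\varphi_0-\varphi+\pi$. Let $\Theta^0(\varphi),\dots,\Theta^3(\varphi)$ be the values of $\operatorname{artanh}s$ at these points. They are analytic in $\varphi$ and change sign under $\varphi\mapsto\varphi+\pi$.

None of the functions $\Theta^0$ and $\Theta^0-\Theta^a$, $a=1,2,3$, vanishes identically. Indeed, $\Theta^1=-\Theta^0$, and at $\varphi=0$ we have $\Theta^0=0$ but $\Theta^2,\Theta^3\ne0$. By the change of sign, none of them is constant. So there is a closed interval of $\varphi$ on which their derivatives do not vanish, the four points are regular, and $v_2\neq0$ at the first point. Let $I$ be the corresponding interval of values of $Z$.

For small $\eps$, the map $\Pi$ is a four-sheeted covering over a fixed neighborhood of $\{\frac12\}\times I$. Let $\theta^a(y)$ be the phase on sheet $a$ over $(\frac12,y)$. For $(y_1,\dots,y_m)\in I^m$ and $(j,a)\ne(i,0)$, consider $\theta^0(y_i)-\theta^a(y_j)$. By \eqref{E:phase}, its derivative in $y_i$ is of exact order $1/\eps$. The set where it lies within $\sqrt\eps$ of $2\pi\mathbb Z$ therefore has measure $O(\sqrt\eps)$. Choose $(y_1,\dots,y_m)$ outside these finitely many sets, and let $(t_i,\theta_i)$ be the point of sheet $0$ over $(\frac12,y_i)$.

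Property (i) follows because $\partial_tq_1=\eps(-v_2+O(\eps))$ and $\partial_tq_2=O(\eps^2)$. For (ii), note that $q_1=O(\eps^2)$ on $W_2$, whereas $q_1$ is of exact order $\eps$ on the windows. The preimage of the $j$-th window in $W_1$ consists of $Q_j$ and three other pieces of diameter $O(\eps^2)$. On these pieces the phase is within $O(\eps)$ of $\theta^a(y_j)$, $a=1,2,3$. A small displacement changes the phase by a small amount, and (ii) follows.
\end{proof}

Property (ii) implies that the windows are pairwise disjoint. They are also disjoint from the windows of $W_2$.

\subsection{Realization of the kicks}\label{SS:kicks}

\begin{lemma}\label{L:kick}
Let $K$ be a kick, written in the variable $\vartheta=\theta-\theta_j$. There is a function $\eta$ supported in the $j$-th window, with $\eta/\kappa_1$ tame, that has the following property. For $|\vartheta|\le\sqrt\ell/3$ and $|w|=O(\ell^{-C})$, the transition of $X_\eta$ from $t=t_j-3\eps^2$ to $t=t_j+3\eps^2$ differs from $K$ by a small map.
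\end{lemma}

\begin{proof}
Use $(t,\theta)$ as coordinates on the window. We look for $\eta$ supported in $|t-t_j|\le2\eps^2$, with $\eta/\kappa_1$ tame. In the flow-box coordinates $t,\theta,z=\kappa_1w$, completed by the radius, the field $V$ is then $\kappa_1$ times a tame field. So the transition is the identity plus $\int V\,dt$, up to $\kappa_1^2$ times a tame error. With the same error we may linearize $V$ in $\eta$, evaluate it on $W_1$, and ignore $Y$.

The orbits end on the sphere where they began, since $\Ham_\eta$ is conserved and equals $\Ham$ at both ends. The change in $\theta$ is small. Up to a small error, the change in $w$ is $\kappa_1^{-1}\mathcal M\eta(\theta)$, where $\mathcal M\eta$ is the integral of the linearized component $dz(V)$.

Along $W_1$ we have $dz=\lambda(t)^{-1}dz_2$, where $\dot\lambda=(\eps sA_2+i\Lambda_2)\lambda$ and $\lambda(0)=1$. Both $|\lambda|$ and $1/|\lambda|$ are bounded. By the definition of a deformation rule,
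\[
\mathcal M\eta=\frac1\eps\int\lambda^{-1}\big(e_0\cdot{\bf j}+e_1\cdot\partial_t{\bf j}\big)\,dt ,
\]
where $e_0=(0,0,ic_*)+O(\eps)$ and $e_1=O(\eps)$, together with their derivatives in $(t,\theta)$.

Integrate the second term by parts. Then substitute $\partial_k\eta=\eta_t\,\partial_kt+\eta_\theta\,\partial_k\theta$, and integrate the terms in $\eta_t$ by parts. Lemma \ref{L:windows}(i) gives $\partial_1\theta=-(\partial_tq_2/\partial_tq_1)\,\partial_2\theta=O(\eps)\,\partial_2\theta$. We obtain
\[
\mathcal M\eta=\int\big(B\,\eta_\theta+C\,\eta\big)\,dt,\qquad B=\eps^{-1}\lambda^{-1}\,\partial_2\theta\,\big(ic_*+O(\eps)\big),
\]
with $B$, $1/B$ and $C$ moderate. Since $\partial_2\theta$ is real and nonzero, $\partial_t\arg B=-\omega_2+O(\eps)$.

Let $\chi_1,\chi_2\ge0$ be moderate functions of $t$ with integral one, supported where $t-t_j$ lies in $[-2\eps^2,-\eps^2]$ and in $[\eps^2,2\eps^2]$ respectively. Put $B_k=\int B\chi_k\,dt$ and $C_k=\int C\chi_k\,dt$. The arguments of $B_1$ and $B_2$ differ by an amount of exact order $\eps^2$. So $B_1,B_2$ form a real basis of $\CC$ whose dual basis is moderate.

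For $\eta=\kappa_1\sum_k\chi_k(t)g_k(\theta)$ with real $g_k$, the equation $\mathcal M\eta=\kappa_1P$ reads
\[
B_1g_1'+B_2g_2'+C_1g_1+C_2g_2=P .
\]
This is a linear system of ordinary differential equations for $(g_1,g_2)$, with moderate coefficients, on an interval of negligible length. Its solution vanishing at $\theta_j$ is tame. Multiply it by a tame cutoff that is supported in $|\vartheta|<\sqrt\ell$ and equals one on $|\vartheta|\le\sqrt\ell/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:perturb}]
Note that $a_1\ne a_2$ exactly when $b_{11}+b_{22}\ne0$. By Theorem \ref{T:model} there is an attainable map $F'$ that is $\delta/2$-close to $F$ in $C^r(\Ball)$. Let $m$ be the length of a word that attains it; we may take $m\geq2$.

Choose $m/2$ windows on each of $W_1$ and $W_2$. Number them $0,\dots,m-1$, with the even ones on $W_1$, and put $\theta_m=\theta_0$. In the variables $\vartheta=\theta-\theta_j$, Lemma \ref{L:passage} gives passages $T_1,\dots,T_m$ between consecutive windows, with certain constants $u_j,u_j'$. Choose kicks $K_0,\dots,K_m$ that attain $F'$ for these constants.

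Use Lemma \ref{L:kick} to realize $K_j$ in window $j$ for $0<j<m$, and $K_0K_m$ in window $0$. Let $\eta_\eps$ be the sum of the resulting functions. It is small, so it tends to zero in $C^\infty$.

On the section $t=t_0-3\eps^2$ use the chart $\Psi=K_m^{-1}\psi$, and follow the orbits of $\Psi(\Ball)$. We claim, by induction on $j$, that during their $j$-th transit along $W_1$ or $W_2$ they agree with the model up to a small error. If this holds on entering the transit, their phase is within $o(\sqrt\ell)$ of $\theta_j$. By Lemma \ref{L:windows}(ii), they meet the support of $\eta_\eps$ only while crossing $Q_j$. There Lemma \ref{L:kick} applies, and Lemma \ref{L:passage} carries them to the next transit. All the model maps are tame, so the errors remain small.

The phases $\theta_j$ are separated, so the orbits first return to $\Psi(\Ball')$ after exactly $m$ passages. Up to a small error, the return map is
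\[
\Psi^{-1}\,T_mK_{m-1}\cdots K_1T_1\,K_0K_m\,\Psi=\psi^{-1}\mathcal W\psi .
\]
This converges to $F'$ in $C^r(\Ball)$.
\end{proof}

\subsection{The generic alternative}

\begin{theorem}\label{T:main}
Fix the kinetic energy and the constraints of a system as in Section \ref{S:Geometry}. For a generic potential $U\in C^\infty(\bar Q)$, every local minimum $q_0$ at which $\Sp\ne0$ is nondegenerate and has distinct frequencies. The numbers $\Sp_j=\Sp(f_j,f_j)$ at $q_0$ are nonzero, and one of the following holds.
\begin{enumerate}
\item[(i)] $\Sp_1\Sp_2>0$. Every energy sphere close to the rest state contains one source and one sink, and all its other orbits run from the source to the sink.
\item[(ii)] $\Sp_1\Sp_2<0$ and $\tr\Sp(q_0)\neq0$. The system is universal at the rest state.
\item[(iii)] $\Sp_1\Sp_2<0$ and $\tr\Sp(q_0)=0$. The system is universal for volume-preserving maps at the rest state.
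\end{enumerate}
\end{theorem}

\begin{proof}
The boundaries of the closed sets $\{\Sp=0\}$ and $\{\tr\Sp=0\}$ are nowhere dense. Let $\mathcal O$ be the set of Morse functions that have no critical point on these boundaries, have distinct frequencies at each minimum, and satisfy $\Sp_1\Sp_2\neq0$ at each minimum where $\Sp\ne0$. We can move each critical point, change the frequencies and rotate the normal modes at will. So $\mathcal O$ is open and dense. On $\mathcal O$ the minima vary continuously and keep their type. The potentials for which all the ratios $\omega_1/\omega_2$ are irrational form a residual subset.

In case (i) we use Lemma \ref{L:normal}. Since $\Sp_j=-b_{jj}$, we may choose the sign of $s$ so that $A_1,A_2>0$. Outside two fixed small polar caps, $s$ decreases strictly along $X$. In the southern cap, with coordinates $z_1,z_2$, the symmetric part of the Jacobian matrix of $X$ is at most $-c\eps$ for some $c>0$. This cap is forward invariant, so the flow contracts it to a sink. The northern cap is its image under $R$. This proves (i).

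In cases (ii) and (iii), $\Sp(q_0)$ is not a multiple of the metric. Hence $b_{12}$ and $b_{21}$ are nonconstant trigonometric polynomials in the angle of the frame $f_1,f_2$. An arbitrarily small change of the Hessian thus makes the rest state reversing.

Choose a countable dense family of orientation-preserving embeddings that contains a dense family of those of Jacobian one. For $F$ in this family and $r\in\mathbb N$, define $\mathcal U_{F,r}\subset\mathcal O$ by the following requirement. At each minimum of type (ii), and at each minimum of type (iii) if $F$ has Jacobian one, there is a return map at $C^r$-distance less than $1/r$ from $F$, whose orbit segments are at distance less than $1/r$ from the rest state.

This set is open. It is dense by Theorem \ref{T:perturb}, applied at each of the finitely many minima. The intersection of these sets is residual, and it gives (ii) and (iii).
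\end{proof}

\begin{remark}
Case (iii) occurs for a homogeneous ball rolling on a surface. Let ${\bf v}$ be the velocity of the center and ${\bf n}$ the unit normal. Then $\dot s$ is a constant multiple of $({\bf n}\times{\bf v})\cdot\dot{\bf n}$. This quadratic form is traceless, and it vanishes only at umbilic points.
\end{remark}

\section{Back to the Example: Generic Convex Bodies}\label{S:Back}

We now keep the gravitational force and vary the body. Let $\mathcal B_\I$ be the space of functions $h$ as in Section \ref{S:Example}, with the inertia tensor $\I$ prescribed. Let $\mathcal B_{\rm hom}$ be the space of those $h$ whose body has its centroid at the origin, with $\I$ the inertia tensor of the homogeneous body of unit mass. Both are Baire spaces in the $C^\infty$ topology.

\subsection{Universality}

\begin{theorem}\label{T:body}
For a generic body in $\mathcal B_{\rm hom}$, the height $h$ has a unique global minimum, and the rolling motion \eqref{E:body} is universal at the corresponding rest state. The same holds in $\mathcal B_\I$ if and only if $\I$ is not a multiple of the identity.
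\end{theorem}

\begin{proof}
If $\I$ is scalar, every body has a smooth invariant measure. This is a theorem of Yaroshchuk; see \cite[Section 2]{BM02}. By Poincar\'e recurrence, no return map can then be close to a contraction of $\Ball$. Assume from now on that $\I$ is not scalar.

\emph{Changing the shape is a deformation rule.} Replace $h$ by $h+\eta$, and keep the coordinates $(p,s)$ of the original body. By \eqref{E:body}, $\dot\Om$ is a smooth function of $\gam,\Om,\rh,\dot\rh$, and $\rh$ changes by $\eta\gam+\nabla\eta$. At the rest state, the linear part of the change in $J\dot\Om$ is $g\,\gam_0\times\nabla\eta$. Its scalar product with $\xi_k$ is $-g\,f_k\cdot\nabla\eta$ for $k=1,2$, and zero for $k=3$. So we have a deformation rule with $c_*=g$.

\emph{Reversing rest states are dense.} At a critical point of $h$, the metric for which $f_1,f_2$ are orthonormal is
\[
{\bf u}\longmapsto h_0^2|{\bf u}|^2+\min\{\I\xi\cdot\xi:\ \gam_0\times\xi={\bf u}\}.
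\]
It is conformal to the Euclidean metric only if the quadratic form $\I^{-1}$ is isotropic on $\gam_0^\perp$. This happens for at most four values of $\gam_0$.

By a small change of $h$ near a global minimum, we make that minimum unique and nondegenerate and move it away from these four points. We then change the Hessian slightly, so that $f_1\cdot f_2\ne0$ and $\omega_1/\omega_2\notin\mathbb Q$. Finally we multiply it by a number close to one, so that $b_{12}b_{21}\ne0$, using Proposition \ref{P:body}(ii). By Proposition \ref{P:body}(i),
\[
b_{11}/b_{22}=-\omega_1^2/\omega_2^2 .
\]
The rest state is therefore reversing, and $b_{11}+b_{22}\ne0$.

\emph{The space $\mathcal B_\I$.} Consider the bodies with a unique and nondegenerate global minimum that have a return map at $C^r$-distance less than $1/r$ from a given $F$, with orbit segments at distance less than $1/r$ from the rest state. They form an open set, which is dense by Theorem \ref{T:perturb}. Intersect these sets over $r$ and over a countable dense family of maps $F$.

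\emph{The space $\mathcal B_{\rm hom}$.} Openness holds as before, because $\I$ depends continuously on $h$. For density, first approximate the body by a real-analytic one that is not an ellipsoid and has non-scalar inertia. Choose a cap $O\subset S^2$ on whose closure $h>\min h$.

The ten moments of order at most two of the body are $C^1$ functions of $h$. Their derivative in the direction $\eta$ sends a polynomial $p$ of degree at most two to $\int p\,\eta\,dA$, the integral being over the boundary of the body. The part of the boundary corresponding to $O$ lies in no quadric. So this derivative maps some ten-dimensional space of functions supported in $O$ onto $\R^{10}$.

By the implicit function theorem, any small change of $h$ near the minimum can be compensated by a small change in $O$, so that the volume, the centroid and $\I$ are all unchanged. The compensation does not affect the motion near the rest state. Hence all the perturbations used above can be made within $\mathcal B_{\rm hom}$.
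\end{proof}

\subsection{Strange attractors}

By a \emph{discrete Lorenz attractor} we mean the attractor of a map that is $C^1$-close to the time-one map of a geometric Lorenz flow, as in \cite{TS}.

\begin{corollary}\label{C:attractors}
In $\mathcal B_{\rm hom}$, and in $\mathcal B_\I$ for non-scalar $\I$, an open and dense set of bodies have the following property. There is an interval of energies on each level of which the flow has a suspended hyperbolic Plykin attractor, a suspended discrete Lorenz attractor and a stable periodic orbit, together with the repellers obtained from them by time reversal.

The flow of such a body has positive topological entropy. It is not topologically equivalent to any flow that preserves a locally finite measure of full support. For a generic body, intervals of this kind accumulate at the energy of rest.
\end{corollary}

\begin{proof}
Choose a diffeomorphism $F$ of $\Ball$, isotopic to the identity, that has a Plykin attractor on an attracting disc, a discrete Lorenz attractor and a sink, in three disjoint balls. All three persist under $C^1$-small changes of $F$. The bodies with a return map sufficiently close to $F$ form an open set, which is dense by Theorem \ref{T:body}. Return maps persist at nearby energies, and $R$ turns attractors into repellers.

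The Plykin attractor has positive entropy. The basins of the stable periodic orbits contain an open set of non-recurrent points inside a compact invariant set, which rules out the measure. The last assertion follows from universality.
\end{proof}

\begin{remark}
The set in Corollary \ref{C:attractors} is open, so it contains a dense set of real-analytic bodies. The motions can be taken as close to rest as we wish. Along them the reaction of the plane is close to $g\gam$. The body therefore stays in contact with the plane, and an arbitrarily small coefficient of static friction is enough to prevent slipping.
\end{remark}

\end{document}
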